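# The main gap for ℵ₁-saturated models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the main gap for the ℵ₁-saturated models of an arbitrary countable complete first order theory, answering a question of Shelah. Either there are $2^\lambda$ such models in every large enough $\lambda=\lambda^{\aleph_0}$, or the models decompose along well founded trees and their number in $\aleph_\alpha$ is at most $\beth_\gamma(|\alpha|+\aleph_0)$ for a fixed $\gamma<(2^{\aleph_0})^+$. The proof develops a dimension theory for all countable stable theories which uses neither regular types nor finite weight.

## Annotated content

**§0 Introduction**

**§1 The algebra of supports**
[Orthogonality of types determines a complete Boolean algebra (1.2). Its order is domination by infinite powers (1.4).]

**§2 Bases**
[Good types take the place of regular types. Each has, inside the given model, a Morley set which isolates it (2.5).]

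**§3 Decompositions**
[We define rigidity, decompose the models of rigid theories with NDOP (3.3), and count them in the shallow case (3.4).]

**§4 Deep theories**
[We code sets of ordinals in the models.]

**§5 Non-rigid theories**
[By Baire category, one failure of rigidity yields uncountably many orthogonal failures over a countable set (5.1). These code stationary sets (5.2).]

**§6 Concluding remarks**

## §0 Introduction

Superstability provides regular types, and through them dimensions which determine the sufficiently saturated models. One aim of Shelah's work on strongly dependent theories [Sh:863] is to recover such a theory under weaker assumptions. It conjectures a dimension theory for strongly³ stable theories (§5(E) there), and finds a substitute for regular types under a related assumption (§5(G)). A natural test for any such theory is Question 4.1(1) of [Sh:702]: prove the main gap for ℵ₁-saturated models. For countable theories this is recorded as open in [Sh:E108].

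The superstable case is Chapter X of [Sh:c]. Hart, Pillay and Starchenko [HPS95] settled the 1-based case. Further work on the strictly stable case is due to Hernández [He92], Hyttinen [Hy95], and Laskowski and Shelah [LS06], [LS11]. The last paper singles out the question whether, in a shallow theory with NDOP, every type is non-orthogonal to a regular type. We solve the main gap problem for all countable theories without deciding that question.

Let $T$ be countable and complete, with infinite models. Let $I(\lambda)$ be the number of its ℵ₁-saturated models of cardinality $\lambda$, up to isomorphism, and put $\mathfrak c=2^{\aleph_0}$.

**0.1 Theorem.**

1. Suppose $T$ is stable, has NDOP, is rigid (3.1) and is shallow (2.1). Then every ℵ₁-saturated model is built from a well founded tree of models of cardinality at most $\mathfrak c$, by taking prime models over independent families. Moreover, for some $\gamma<\mathfrak c^+$ and all $\alpha$,
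$$I(\aleph_\alpha)\le\beth_\gamma(|\alpha|+\aleph_0).$$
2. Otherwise $I(\lambda)=2^\lambda$ for every large enough $\lambda=\lambda^{\aleph_0}$.

Dimensions will be attached to the elements of a Boolean algebra, which need not be atomic. This creates a difficulty absent from the superstable case: the way a dimension splits into parts may depend on parameters from elsewhere in the model. Rigidity excludes the harmful form of this dependence, and §5 shows that its failure is a non-structure property.

Making a tuple fork as much as possible, and comparing domination with orthogonality, go back to [Sh:c, V]. Coding by ordinal ranks and by ladder systems are also Shelah's methods. The limit types of §5 were suggested by Ziegler's construction of indecomposable modules [Zi84] and by the minimal types of [LS11].

**0.2 Notation.** In §§1–5, $T$ is stable and we work in $\mathfrak C=\mathfrak C^{\rm eq}$.

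1. *Models* $M,N$ are ℵ₁-saturated elementary submodels of $\mathfrak C$. *Tuples* are countable. *Types* are complete types of tuples over $\mathfrak C$.
2. A type $p$ is *based on* $A$ if it does not fork over $A$. Then $p|A$ is its restriction to ${\rm acl}(A)$, and a *Morley set* of $p$ over $A$ is an $A$-independent set of realizations of $p|A$.
3. $A$ *dominates* $B$ over $C$ if $D\downarrow_C A$ implies $D\downarrow_C AB$.
4. *Isolated* and *prime* mean $\mathbf F^a_{\aleph_1}$-isolated and $\mathbf F^a_{\aleph_1}$-primary. $M[A]$ denotes a prime model over $M\cup A$.
5. $\mathfrak B$ denotes an elementary submodel of some $(\mathcal H(\chi),\in)$ to which the objects under discussion belong. It is *closed* if it is closed under $\omega$-sequences. In that case $N\cap\mathfrak B$ is a model.

Besides the forking calculus we use the following standard facts; see [Sh:c, III–V] or [Pi96, §1.4].

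**0.3 Fact.**

1. Over every $A$ there is a prime model $N$, unique up to isomorphism over $A$, and of cardinality at most $(|A|+2)^{\aleph_0}$. It embeds over $A$ in every model containing $A$. It has no indiscernible set over $A$ of size $>\aleph_1$, and it is prime over $A\cup(N\cap\mathfrak B)$. A tuple is isolated over $A$ iff it lies in some prime model over $A$.
2. $A$ dominates $M[A]$ over $M$. If $a$ dominates $b$ over $M$, then $b$ is isolated over $Ma$. If the $A_i$ are independent over $C$ and $A_i$ dominates $B_i$ over $C$, then the $B_i$ are independent and $\bigcup A_i$ dominates $\bigcup B_i$ over $C$.
3. Types based on $M$ are orthogonal iff their realizations over $M$ are always independent. A type orthogonal to each $q_i$ is orthogonal to their product. If $p$ is based on $CA$ and orthogonal to $C$, and $A\downarrow_C B$, then $p$ is orthogonal to $CB$.
4. If $X$ contains a countable base of $p$ and an uncountable Morley set of $p$ over it, and $M$ is prime over $X$, then $p|X\vdash p|M$.
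5. If $\langle A_s\rangle$ is independent over $C$, then $\bigcup_{s\notin\mathfrak B}A_s$ is independent over $C$ from $(N\cap\mathfrak B)\cup\bigcup_{s\in\mathfrak B}A_s$. Also $N\cap\mathfrak B\downarrow_{N'\cap\mathfrak B}N'$.

We quote two further results.

**0.4 Fact.**

1. ([Sh:c, VIII §3, X §2]) If $T$ is unstable, or is stable and has DOP, then $I(\lambda)=2^\lambda$ for every large enough $\lambda=\lambda^{\aleph_0}$.
2. ([LS06]; for superstable $T$, [Sh:c, X]) Let $T$ be countable and stable with NDOP. Let the models $M_i\supseteq M$ be independent over $M$, and let $N$ be prime over their union. Then every non-algebraic type based on $N$ is non-orthogonal to some $M_i$.

NDOP is the statement in (2) for two models. The general case follows from the case of countably many, since a tuple from $N$ is isolated over countably many $M_i$.

## §1 The algebra of supports

**1.1 Definition.**

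1. For a set $P$ of types, $P^\perp$ is the set of types orthogonal to all members of $P$. Let $\mathbb B$ be the complete lattice of the sets $P=P^{\perp\perp}$. Its least element $0$ consists of the algebraic types.
2. The *support* of $p$ is $[p]=\{p\}^{\perp\perp}$. Thus $[p]\le[q]$ iff every type orthogonal to $q$ is orthogonal to $p$.
3. $[A]$ is the join of the supports of the types based on $A$. For a tuple $b$, $[b/A]$ is the support of the non-forking extension of ${\rm stp}(b/A)$. For a set $B$, $[B/A]$ is the join of the $[b/A]$ for tuples $b$ from $B$.
4. An element of $\mathbb B$ is *$A$-invariant* if every automorphism over ${\rm acl}(A)$ fixes it.

**1.2 Theorem.** *If $p,q$ are not orthogonal, then $[p]\wedge[q]\ne0$. Hence $\mathbb B$ is a complete Boolean algebra, in which orthogonality is disjointness of supports.*

*Proof.* Let $p,q$ be based on $M$, and let $a,b$ be dependent realizations of $p|M$ and $q|M$. Call a tuple $m$ *admissible* if $m\downarrow_M b$ and $m\downarrow_{Ma}b$. Countable increasing unions preserve admissibility, and $a$ cannot fork $\omega_1$ times. So there is an admissible $m$ such that $a\downarrow_{Mm}m'$ for every admissible $m'\supseteq m$.

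Choose $n$ in the same way with $a,b$ interchanged, and place it so that $m\downarrow_{Mab}n$. Then
$$m\downarrow_{Ma}bn,\qquad m\downarrow_M bn,\qquad n\downarrow_M am. \tag{$*$}$$
Since $m\downarrow_M b$, we have $a\notin{\rm acl}(Mm)$. It suffices to prove $[a/Mm]\le[p]\wedge[q]$.

Let $r$ be non-orthogonal to ${\rm stp}(a/Mm)$. We must show that it is non-orthogonal to $q$ and to $p$, so we may replace it by a conjugate over ${\rm acl}(Mm)$. We may then choose tuples $e,c$ such that $r$ is based on $e$, $c$ realizes $r|Mme$, and
$$e\downarrow_{Mm}a,\qquad c\not\downarrow_{Mme}a,\qquad ec\downarrow_{Mma}bn.$$
Now $mec\downarrow_{Ma}b$, and $mec$ forks with $a$ over $Mm$. By the choice of $m$, it forks with $b$ over $M$. By $(*)$ we have $me\downarrow_M bn$, so
$$c\not\downarrow_{Mme}b. \tag{$**$}$$
Thus $r$ is non-orthogonal to $q$. This proves $[a/Mm]\le[q]$, and by symmetry $[b/Mn]\le[p]$.

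By $(*)$ we also have $n\downarrow_M amec$. So $c$ realizes $r|Mmen$, and by $(**)$ it forks with $b$ over $Mmen$. As $b\downarrow_{Mn}me$, the type $r$ is non-orthogonal to ${\rm stp}(b/Mn)$, and hence to $p$.

Finally, two non-algebraic types are now orthogonal iff they have no common non-algebraic lower bound in the quasi-order $[p]\le[q]$. So $\mathbb B$ is the regular open algebra of this quasi-order. $\square_{1.2}$

We say that $x$ *meets* $y$ if $x\wedge y\neq0$, and that $p$ is *below* $x$ if $[p]\le x$.

**1.3 Claim.**

1. $[\bigotimes_n q_n]=\bigvee_n[q_n]$. Antichains below $[p]$ are countable. Hence every $x\le[p]$ is a support, and any join which covers $[p]$ has a countable subjoin which does.
2. If $x$ is $A$-invariant and $B$-invariant and $A\downarrow_C B$, then $x$ is $C$-invariant.
3. An $M$-invariant support is the support of a type based on $M$. So every $M$-invariant $x\le[M]$ is a join of such supports. If $A$ dominates $B$ over $M$, then $[B/M]\le[A/M]$.
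4. If $A\downarrow_C B$, then $[CA]\wedge[CB]=[C]$.
5. Let $[p]\le[M]$. The join of all conjugates of $[p]$ over $M$, called its *hull* over $M$, equals the join of any infinite independent sequence of conjugates. In particular it is a support. If two independent conjugates are disjoint, then $[p]=0$.

In (5), conjugates are called independent if they come from independent conjugates of a countable base.

*Proof.* (1) The first statement is 0.3(3). Given an uncountable antichain below $[p]$, a realization of $p$ over a suitable model would fork with every member of an uncountable independent set.

(2) Given $\pi$ fixing ${\rm acl}(C)$, conjugate $B$ over ${\rm acl}(CA)$ so that $B\downarrow_C A\,\pi(A)$. By stationarity some automorphism over ${\rm acl}(CB)$ agrees with $\pi$ on ${\rm acl}(CA)$. So $\pi x=x$.

(3) Let $[p]$ be $M$-invariant, with $p$ based on a countable $B$. Choose a countable $C\subseteq M$ with $B\downarrow_C M$. By (2), $[p]$ is $C$-invariant, and we can move $B$ into $M$ over ${\rm acl}(C)$. The rest follows from this and 0.3(3).

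(4) Let $p$ be based on $CA$. Then $[p]\setminus[C]$ is a $CA$-invariant support. So it is the support of a type based on some $A'$ with $A'\downarrow_C B$. Apply 0.3(3).

(5) By (1), all the conjugates lie below $[q]$ for a single $q$ based on $M$. This gives the last statement. It also shows that in an independent sequence of length $\omega_1$ some member is below the join of the earlier ones. By indiscernibility, every conjugate lies below the join of any infinite independent sequence from which it is independent. Apply this twice, through an auxiliary sequence independent from the given data. $\square_{1.3}$

Note that 0.4(2) now says $[N]=\bigvee_i[M_i]$.

**1.4 Theorem.** *Let $p,q$ be based on $M$, with $[p]\le[q]$. Then there is a countable base $B\subseteq M$ for both such that every Morley sequence of $q$ over $B$ of length $\omega$ dominates, over $B$, some realization of $p|B$.*

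*Proof.* Let $a$ realize $p|M$. We build models $M_i$, starting with $M_0=M$ and taking prime models over unions at limits. Suppose $[a/M_i]$ meets $[M]$. By 1.3(3) it meets the support of a type based on $M$ which is either $q$ or orthogonal to $q$. Let $e_i$ realize this type over $M_i$ and fork with $a$ over $M_i$, and put $M_{i+1}=M_i[e_i]$.

The process stops at a countable stage $j$. The $e_i$ are independent over $M$, and by induction they dominate $M_j$ over $M$. Since $[a/M_j]\wedge[M]=0$, they dominate $a$ too. List them as $\bar e\bar f$, where $\bar e$ consists of the realizations of $q$. Then $a$ is isolated over $M\bar e\bar f$.

Let $M'=M[\bar f]$. Replacing $a$ by a conjugate over $M\bar e\bar f$, we may assume that it is isolated over $M'\bar e$. Both $p$ and $q$ are orthogonal to ${\rm tp}(\bar f/M)$. So $a$ realizes $p|M'$, and $\bar e$ is a Morley sequence over $M'$.

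Choose a countable $B'\subseteq M'$, containing a base $B_0\subseteq M$ of $p$ and $q$, with $a\bar e\downarrow_{B'}M'$ and ${\rm stp}(a/B'\bar e)\vdash{\rm tp}(a/M'\bar e)$. Every tuple independent from $\bar e$ over $B'$ is conjugate over ${\rm acl}(B'\bar e)$ to a tuple from $M'$. Hence $\bar e$ dominates $a$ over $B'$. Lengthen $\bar e$ if necessary, and move $B'$ into $M$ over ${\rm acl}(B_0)$. $\square_{1.4}$

If the Morley sequence in 1.4 is one over a set $X\supseteq B$, then the realization realizes $p|X$ and is dominated by it over $X$.

**1.5 Claim.** *Let $x$ be $M$-invariant and let $d$ be a tuple. There is a tuple $m$ with $[m/M]\le x$ and $[d/Mm]\wedge x=0$. Moreover $d\downarrow_{Mm}M[m]$.*

*Proof.* By 1.3(3), $[m/M]\le x$ iff $m$ is independent over $M$ from every realization of every type based on $M$ and orthogonal to $x$. This is preserved by countable increasing unions. Choose such an $m$ so that no larger such tuple makes $d$ fork further. Then $d\downarrow_{Mm}M[m]$.

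Suppose $[d/M[m]]$ meets $x$. Then $d$ forks over $M[m]$ with some $b$ such that $[b/M[m]]\le x$. By the criterion above, $[M[m]b/M]\le x$. This contradicts the choice of $m$. $\square_{1.5}$

## §2 Bases

We begin with a version of depth adapted to supports.

**2.1 Definition.** By induction on $\alpha$, put $d_\alpha=\bigvee\{[p]:{\rm dp}(p)<\alpha\}$, and let ${\rm dp}(p)\le\alpha$ mean that
$$[Cc]\setminus[C]\le d_\alpha\quad\text{whenever $C$ is countable and }[c/C]\le[p].$$
If there is no such $\alpha$, then ${\rm dp}(p)=\infty$. The theory is *shallow* if some $d_\alpha$ is $1$, and *deep* otherwise.

The $d_\alpha$ increase and are fixed by all automorphisms. There are at most $\mathfrak c$ types up to conjugacy, so the sequence is constant from some $\gamma_T<\mathfrak c^+$ on.

**2.2 Definition.** Let $N$ be a model.

1. A set $X\subseteq N$ *settles* $x\in\mathbb B$ if $[N/M]\wedge x=0$ for every model $M$ with $X\subseteq M\subseteq N$.
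2. $\mu_N(p)$ is the least uncountable $\mu$ such that some set of size at most $\mu$ settles $[p]$.
3. A non-algebraic type $t$ based on $N$ is *good* in $N$ if $\mu_N$ and ${\rm dp}$ are constant on the non-algebraic types based on $N$ and below $[t]$.

**2.3 Observation.**

1. $\mu_N$ and ${\rm dp}$ depend monotonically on the support. So below every non-zero $N$-invariant $x\le[N]$ there is a good type.
2. If $t$ is good and $[t]\le d_\alpha$, then ${\rm dp}(t)<\alpha$.
3. If $t$ is based on $X\subseteq N$ and $t|X\vdash t|N$, then $X$ settles $[t]$. The converse holds when $X$ contains an uncountable Morley set of $t$ over a countable base.

*Proof.* (1) Minimize. (2) Some non-algebraic type below $[t]$ has depth $<\alpha$. Move its base into $N$ over a base of $t$. (3) Use 0.3(3) and 0.3(4). $\square_{2.3}$

**2.4 Claim.** *If $t$ is good in $N$ and based on $X\subseteq N$, and $|X|<\mu_N(t)$, then $t|X$ is realized in $N$.*

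*Proof.* If $\mu_N(t)=\aleph_1$, use saturation. Otherwise we may assume that $X$ contains an uncountable Morley set of $t$. Let $M\subseteq N$ be prime over $X$, so that $t|X\vdash t|M$.

Consider the complete types over countable algebraically closed sets $C\subseteq N$ which are consistent with $t|M$. They are closed under countable increasing unions, so one of them has no forking extension of the same kind. Let $d$ realize it together with $t|M$. Then $d\downarrow_C N$. Let $s$ be the non-forking extension of ${\rm tp}(d/N)$. We are free to enlarge $C$, and we always keep $t$ based on $C_0=C\cap M$ and $C\downarrow_{C_0}M$.

$\circledast_1$ $s$ is orthogonal to $t$.

[Why? Otherwise $[s]\wedge[t]$ is the support of a non-algebraic type based on $N$. As $t$ is good, $XC$ does not settle it. So there are a model $M'$ with $XC\subseteq M'\subseteq N$ and a realization $d'$ of $s|M'$ which forks with $N$ over $M'$. Then $d'$ realizes $t|X$, and hence $t|M$. This contradicts the choice of $C$.]

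$\circledast_2$ $s$ is orthogonal to $M$.

[Why? Otherwise, by $\circledast_1$, it is non-orthogonal to some $r$ based on $M$ and orthogonal to $t$. Enlarge $C$ so that $r$ is based on $C_0$ and the non-orthogonality is witnessed over $C$. Let $m\in M$ realize $r|C_0$, and hence $r|C$. Choose $d'$ realizing $s|C$ with $d'\not\downarrow_C m$ and $d'\downarrow_{Cm}M$. Then $d'\downarrow_{C_0m}M$, and $d'\downarrow_{C_0}m$ by orthogonality. So $d'$ realizes $t|M$, again a contradiction.]

Now let $d'\in N$ realize $s|C$. By $\circledast_2$ and $C\downarrow_{C_0}M$, it realizes $s|CM$, and hence $t|M$. $\square_{2.4}$

**2.5 Theorem.** *Let $t$ be good in $N$ and based on a countable $B\subseteq N$. Then $N$ contains a Morley set $I$ of $t$ over $B$ such that $t|BI\vdash t|N$.*

*Proof.* Let $\mu=\mu_N(t)$. Choose $X\supseteq B$ of size $\mu$ with $t|X\vdash t|N$, and list the finite tuples from $X$ as $\langle c_i:i<\mu\rangle$. We build an increasing continuous sequence of Morley sets $I_i\subseteq N$, adding countably many elements at each step, so that

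$\circledast$ $c_i$ is independent over $BI_{i+1}$ from every Morley set of $t$ over $BI_{i+1}$ in $\mathfrak C$.

For $I=\bigcup_i I_i$ we then have $t|BI\vdash t|X$, as required.

At step $i$, local character gives a countable Morley sequence $\bar e$ over $BI_i$, in $\mathfrak C$, such that $I_i\bar e$ satisfies $\circledast$. We must realize its type over $BI_ic_i$ in $N$. Choose a countable $I'\subseteq I_i$ with $c_i\bar e\downarrow_{BI'}I_i$. Put $B'=BI'c_i$ and $K=I_i\setminus I'$.

By 2.4, $N$ contains a Morley set $J$ of $t$ over $BI_ic_i$ of size $\aleph_1$. Let $M\subseteq N$ be prime over $B'J$, and let $\bar e'\in M$ realize ${\rm stp}(\bar e/B')$. Now $K$ is a Morley set over $B'J$, and hence over $M$, by 0.3(4) applied to the powers of $t$. Thus $\bar e'$, like $\bar e$, is independent from $K$ over $B'$. So it has the required type. $\square_{2.5}$

**2.6 Claim.** *Let $A\subseteq N$ with $|A|\le\mathfrak c$. There are a model $M$ with $A\subseteq M\subseteq N$ and $|M|\le\mathfrak c$, and an $M$-independent set $I$ of tuples from $N$, realizing over $M$ types which are good in $N$, such that $MI$ settles $[M]$.*

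*Proof.* Take a closed $\mathfrak B\supseteq A$ of size $\mathfrak c$, and put $M=N\cap\mathfrak B$. Every type based on $M$ belongs to $\mathfrak B$. Let $\mathcal T$ be a maximal set of pairwise orthogonal good types based on $M$.

The supports of these types have join $[M]$. Indeed, a type $p$ based on $M$ is non-orthogonal to only countably many of them, and this countable set belongs to $\mathfrak B$. If they did not cover $[p]$, elementarity would give a good type in $\mathfrak B$, below $[p]$ and orthogonal to them. It could be added to $\mathcal T$.

For $t\in\mathcal T$ choose a base and a set $I_t$ as in 2.5, both in $\mathfrak B$. By 0.3(5), $I_t\setminus\mathfrak B$ is a Morley set over $M$. The union $I$ of these sets is independent by orthogonality, and $MI$ settles each $[t]$ by 2.3(3). $\square_{2.6}$

## §3 Decompositions

**3.1 Definition.** $T$ is *rigid* if the following holds. Whenever $M\subseteq M'$, $[g/M']\le[M]$, and $p$ is based on $M'g$ with $[p]\le[M']\setminus[M]$, the support $[p]$ is $M'$-invariant.

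Informally, the parts of a dimension which is new over $M$ do not depend on parameters from the old dimensions.

**3.2 Claim.** *Let $T$ be rigid, $M\subseteq N$, and $a$ a tuple from $N$. There is a model $N_a$, with $Ma\subseteq N_a\subseteq N$, which is dominated by $a$ over $M$ and settles $[N_a]\setminus[M]$.*

*Proof.* A *chain* is a well ordered sequence $\langle b_i\rangle$ of tuples from $N$, beginning with $a$ unless it is empty, such that $U=M\cup\bigcup_i b_i$ is dominated by $a$ over $M$. We denote the chain by $U$, and put $U_i=M\cup\bigcup_{j<i}b_j$.

A non-empty chain can be continued by any tuple from a prime model over $U$ in $N$. It can also be continued by any realization in $N$ of $r|U$, if $r$ is based on $U$ and orthogonal to $M$. Put
$$x(U)=\bigvee_i[b_i/U_i]\setminus[M].$$
Call the chain *clean* if $U$ settles $x(U)$. The empty chain is clean, and so are increasing unions of clean chains.

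$\circledast_1$ Let $r$ be based on $U$, orthogonal to $M$, and orthogonal to all but countably many ${\rm stp}(b_i/U_i)$. Then there are arbitrarily large countable $B\subseteq U$ such that every Morley set of $r$ over $B$ is one over $U$.

[Why? Take a large enough countable set $\Gamma$ of indices, containing the exceptional ones, such that $b_i\downarrow_{Mb_{\Gamma\cap i}}U_i$ for $i\in\Gamma$. Then $b_i\downarrow_{U_i}b_\Gamma$ for $i\notin\Gamma$. By orthogonality and induction on $i$, a Morley set over $Mb_\Gamma$ is one over $U$. Take $B=B_0b_\Gamma$, where $B_0\subseteq M$ is countable and large enough, with $b_\Gamma\downarrow_{B_0}M$. Since $r$ is orthogonal to $M$, this $B$ works.]

Fix a clean chain $U^0$. Call a chain *near* if it is non-empty and continues $U^0$ by countably many tuples.

$\circledast_2$ For every near chain and tuple $g$ from $N$, there are a near continuation $U$ and a prime model $M'\subseteq N$ over $U$ such that $[g/M']\le[M]$.

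[Why? Choose a near continuation $U$ such that no further continuation makes $g$ fork. Let $M'\subseteq N$ be prime over $U$, so that $g\downarrow_U M'$. Suppose there is a non-algebraic $r$ based on $M'$ and below $[g/M']\setminus[M]$. Let $d$ realize $r|M'$ and fork with $g$ over $M'$.

Since $U^0$ is clean, $r$ is orthogonal to $x(U^0)$. Continue $U$ to $U'$ by a countable $B_0\subseteq M'$ with $dg\downarrow_{B_0}M'$, and apply $\circledast_1$ to get $B$ with $B_0\subseteq B\subseteq U'$. Let $d'\in N$ realize ${\rm stp}(d/Bg)$. Then $d'$ realizes $r|U'$, so $U'd'$ is a chain. But $g$ forks with $d'$ over $U'$, a contradiction.]

$\circledast_3$ Every near chain has a clean continuation.

[Why? We first continue it in $\omega$ rounds, choosing countably many pairwise orthogonal good types based on the chain. Each round treats one tuple $b_i$ beyond $U^0$, and bookkeeping ensures that all are eventually treated.

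Let $z$ be what is left of $[b_i/U_i]$ after removing $[M]$, $x(U^0)$ and the supports chosen so far. By 2.3(1) and 1.3(1), $z$ is the join of countably many disjoint supports of good types. These types are based on a single tuple $g$ from $N$. Apply $\circledast_2$ to $g$, obtaining $M'$. Since $z\le[M']\setminus[M]$, rigidity shows that these supports are $M'$-invariant. By 1.3(3) they are supports of types based on $M'$, which are again good. Choose these types, and append their bases to the chain.

We obtain a near chain $U$ and pairwise orthogonal good types $t_n$, based on $U$, with $\bigvee_n[t_n]=x(U)\setminus x(U^0)$. For each $n$ take $B_n\subseteq U$ as in $\circledast_1$, and a Morley set $I_n$ over $B_n$ as in 2.5. Then $I_n$ is a Morley set over $U$, and $\bigcup_n I_n$ is independent over $U$. Append its members. The resulting chain is clean by 2.3(3).]

By $\circledast_3$ and transfinite iteration, there is a non-empty clean chain $U$ which contains every tuple from $N$ isolated over it. So $U$ is a model; call it $N_a$.

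It remains to see that $[N_a]\setminus[M]\le x(U)$. Otherwise some non-algebraic $r$ based on $N_a$ is orthogonal to $M$ and to $x(U)$. By $\circledast_1$, $r|B\vdash r|N_a$ for some countable $B\subseteq N_a$. This is impossible, since $r|B$ is realized in $N_a$. $\square_{3.2}$

**3.3 Theorem.** *Let $T$ be rigid with NDOP, and let $A\subseteq N$ with $|A|\le\mathfrak c$. Take $M,I$ as in 2.6, and take $N_a$ as in 3.2 for $a\in I$. Then the $N_a$ are independent over $M$, and $N$ is prime over $M\cup\bigcup_{a\in I}N_a$.*

*Proof.* Independence follows from domination. Let $N'\subseteq N$ be prime over the union. By 2.6 and 3.2, $[N/N']$ is disjoint from $[M]$ and from every $[N_a]$. By 0.4(2) it is disjoint from $[N']$. Since $[N/N']\le[N']$, we get $N=N'$. $\square_{3.3}$

**3.4 Conclusion.** *Theorem 0.1(1) holds.*

*Proof.* Call $N'\supseteq M$ a *cone of depth at most $\beta$ over $M$* if it is dominated over $M$ by a tuple $a$ from $N'$ whose type over $M$ has depth at most $\beta$. Suppose $|M|\le\mathfrak c$. Apply 3.3 to such an $N'$ with $A=Ma$, obtaining $M'$ and cones $N_b$ over $M'$.

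$\circledast$ The type of each $b$ over $M'$ has depth $<\beta$.

[Why? A realization over $M'$ of a type based on $M$ is independent from $a$, and hence from $N'$. So $[b/M']$ is disjoint from $[M]$. The type of $b$ is based on a tuple $c$ from $M'$. Choose a countable $C\subseteq M$ with $c\downarrow_C M$. By domination $[c/C]\le[a/M]$, and so $[b/M']\le[Cc]\setminus[C]\le d_\beta$. Apply 2.3(2).]

Since $T$ is shallow, all types have depth at most $\gamma_T$. So iterating 3.3 gives the well founded tree.

Put $\kappa=|\alpha|+\mathfrak c$. We show by induction on $\beta\le\gamma_T$ that the cones of depth at most $\beta$ and size at most $\aleph_\alpha$ over $M$ have at most $\beth_{\beta+1}(\kappa)$ isomorphism types over $M$. By stationarity and uniqueness of prime models, $N'$ is determined by two pieces of data:

- the isomorphism type of $M'$ over $M$, for which there are at most $2^{\mathfrak c}$ possibilities;
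- the multiplicity among the $N_b$ of each isomorphism type of cones of depth $<\beta$ over $M'$.

There are at most $\beth_\beta(\kappa)$ such isomorphism types and at most $\kappa$ multiplicities. This proves the bound. The same count for an arbitrary model gives $I(\aleph_\alpha)\le\beth_{\gamma_T+2}(\kappa)$, and $\kappa\le\beth_1(|\alpha|+\aleph_0)$. $\square_{3.4}$

## §4 Deep theories

**4.1 Theorem.** *If $T$ is deep and has NDOP, then $I(\lambda)=2^\lambda$ for every $\lambda=\lambda^{\aleph_0}\ge\mathfrak c^{++}$.*

*Proof.* Put $k=1\setminus d_{\gamma_T}\neq0$. Every non-algebraic type below $k$ has depth $\infty$. Hence:

$\circledast_1$ Below every non-zero $x\le k$ there is a type $t$, with a countable base $C$, such that $[Cb]\setminus[C]$ meets $k$ for $b$ realizing $t|C$.

*Stage A: the models.* Let $S\subseteq\lambda$ be unbounded. We build a tree whose nodes $\eta$ carry ordinal labels $\ell(\eta)$ and models $M_\eta$ of size $\mathfrak c$. Put
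$$z_\eta=k\wedge\big([M_\eta]\setminus[M_{\eta^-}]\big),$$
where $\eta^-$ is the predecessor of $\eta$. At the root nothing is subtracted. The root has an arbitrary model and the label $\lambda$.

For each non-algebraic $q$ based on $M_\eta$ and below $z_\eta$, the node $\eta$ gets children $\nu$ with $M_\nu=M_\eta[a_\nu]$, where $a_\nu$ realizes $q|M_\eta$. All the $a_\nu$ are independent over $M_\eta$. For each $q$:

- the root gets $\lambda$ children with label $\alpha+1$, for each $\alpha\in S$;
- a node of the first level with label $\alpha+1$ gets $\mathfrak c^+$ children, all with label $\alpha$;
- any other node $\eta$ gets $\lambda$ children with label $\beta$, for each $\beta<\ell(\eta)$.

The tree is well founded. By recursion let $N_\eta$ be prime over $M_\eta$ and the $N_\nu$ for the children $\nu$ of $\eta$. By induction $N_\nu$ is dominated by $a_\nu$ over $M_{\nu^-}$, because the types of the children of $\nu$ are orthogonal to $M_{\nu^-}$. So the $N_\nu$ for siblings are independent.

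Let $N$ be the model $N_\eta$ at the root. It has cardinality $\lambda$. By 0.4(2), $[N]=\bigvee_\eta[M_\eta]$. By 1.3(4) the $z_\eta$ are pairwise disjoint. By $\circledast_1$, for each $\alpha\in S$ some first level node with label $\alpha+1$ has $z_\eta\neq0$.

*Stage B: the invariants.* Put $Z_\alpha=\bigvee\{z_\eta:\ell(\eta)\ge\alpha\}$, and let $Z'_\alpha$ be the same join with the first level omitted. Then $Z_0=k\wedge[N]$, the $Z_\alpha$ at limits are meets of the earlier ones, and
$$\alpha\in S\iff Z_{\alpha+1}\setminus(Z_{\alpha+2}\vee Z'_{\alpha+1})\ne0.$$

Say that $t$ *$\mu$-feeds* $x$ if $N$ contains a countable base $C$ of $t$ and a Morley set $K$ of $t$ over $C$, of size $\mu$, such that $[Cb]\setminus[C]$ meets $x$ for all $b\in K$. Let $D_\mu(x)$ be obtained from $[N]$ by removing the support of every $p$ based on $N$ such that no type below $[p]$ $\mu$-feeds $x$. These operations commute with isomorphisms of models, extended to automorphisms of $\mathfrak C$. So $N$ determines $S$ once we prove, for $\alpha<\lambda$,
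$$D_{\mathfrak c^+}(Z_\alpha)=Z_{\alpha+1},\qquad D_{\mathfrak c^{++}}(Z_\alpha)=Z'_{\alpha+1}.$$
Fix $\alpha$ and $\mu\in\{\mathfrak c^+,\mathfrak c^{++}\}$. Call $\eta$ *relevant* if $\ell(\eta)>\alpha$ and, in case $\mu=\mathfrak c^{++}$, $\eta$ is not of the first level. By 1.3(3), the next two statements give the equalities.

$\circledast_2$ If $t$ $\mu$-feeds $Z_\alpha$, then $[t]$ meets $z_\eta$ for some relevant $\eta$.

[Why? Let $C,K$ be witnesses. Take a closed $\mathfrak B$ of size $\mu^-$, the predecessor of $\mu$, with $\mu^-\subseteq\mathfrak B$. Put $M^*=N\cap\mathfrak B$. Any $b\in K\setminus\mathfrak B$ realizes $t|M^*$. By 1.3(4), $y=([Cb]\setminus[C])\wedge Z_\alpha$ is disjoint from $[M^*]$. It meets some $z_\nu$ with $\ell(\nu)\ge\alpha$, and necessarily $\nu\notin\mathfrak B$.

Let $\nu_0$ be the first node outside $\mathfrak B$ on the branch to $\nu$, and let $\eta=\nu_0^-$. Then $\eta$ is relevant. By 0.3(5) and domination, $M_\nu\downarrow_{M_\eta}M^*$. By 1.3(4), $b$ forks with $M_\nu$ over $M^*$. So $[t]$ meets $[M_\nu/M_\eta]\le[a_{\nu_0}/M_\eta]\le z_\eta$.]

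$\circledast_3$ If $p$ is based on $N$ and $[p]$ meets $z_\eta$ with $\eta$ relevant, then some $t$ below $[p]$ $\mu$-feeds $Z_\alpha$.

[Why? Choose $t,C$ as in $\circledast_1$ for $[p]\wedge z_\eta$. By conjugation we may take $C\subseteq N$. Some $q$ based on $M_\eta$ has $[t]\le[q]\le z_\eta$. Let $M^*\subseteq N$ be a model of size $\mathfrak c$ containing $CM_\eta$. There are $\mu$ children $\nu$ of $\eta$, associated with $q$ and with labels at least $\alpha$, whose models are jointly independent from $M^*$ over $M_\eta$. Split them into $\mu$ countably infinite packs.

For each pack take a prime model in $N$ over $M^*$ and the $M_\nu$ of the pack. These models are independent over $M^*$, and by 1.4 each contains a realization $b$ of $t|M^*$. The non-zero element $([Cb]\setminus[C])\wedge k$ is disjoint from $[M^*]$. By 0.4(2) it lies below the join of the $z_\nu$ of the pack, and so below $Z_\alpha$.]

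There are $2^\lambda$ choices of $S$. $\square_{4.1}$

## §5 Non-rigid theories

A single failure of rigidity is hard to detect in a model, because the parameter involved might be absorbed by a different choice of base. A countable base cannot absorb uncountably many independent parameters. So we first multiply the failure.

**5.1 Claim.** *Suppose $T$ has NDOP and is not rigid. Then there are models $M\subseteq M_*$, a tuple $w$ from $M_*$, tuples $h,W$, and, for $\alpha<\omega_1$, non-algebraic types $u_\alpha$ definable over $W$ and elements $e_\alpha\in\mathbb B$, such that:*

(a) *$h\downarrow_M M_*$, and $h$ dominates $W$ over $M_*$;*

(b) *the $e_\alpha$ are pairwise disjoint and $Mw$-invariant, and $[u_\alpha]\le e_\alpha\le[Mw]\setminus[M]$;*

(c) *if $Y\supseteq Mw$ and $h\downarrow_M Y$, then no non-zero $x\le[u_\alpha]$ is $Y$-invariant.*

*Proof. Stage A: partitions.* Let $M\subseteq M_1$, $g$ and $p$ witness that $T$ is not rigid. We may assume that $g$ contains the canonical base of $p$. In this stage, hulls are taken over $M_1$.

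Let $H$ be the hull of $[p]$, and let $E$ be the hull of $H\setminus[p]$. Then $0\ne E\le[M_1]\setminus[M]$, and $E=[v]$ for some $v$ based on $M_1$. Let $\langle g_i:i<\omega_1\rangle$ be a Morley sequence of ${\rm tp}(g/M_1)$, and let $x_i$ be the conjugate of $E\wedge[p]$ given by $g_i$. Both $x_i$ and $E\setminus x_i$ have hull $E$. For $j<\omega$ put $y_j=x_j\setminus\bigvee_{i<j}x_i$. The $y_j$ are pairwise disjoint.

$\circledast_1$ Each $y_j$ has hull $E$.

[Why? Suppose that $F$, the complement in $E$ of this hull, is non-zero. By indiscernibility $F\wedge x_l\le\bigvee_{i<j}x_i$ for all $l\ge j$. So $F\le\bigvee_{i<j}x_i$ by 1.3(5). Thus any $j$ of the elements $F\setminus x_i$ have meet $0$, although each is non-zero. Let $l$ be maximal such that $l$ of them have a non-zero meet. The meets over $\aleph_1$ disjoint sets of $l$ indices form an uncountable antichain below $E$. This contradicts 1.3(1).]

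*Stage B: a topology.* Topologize the types in a fixed tuple of variables by declaring open, for each finite set $\Delta$ of formulas, every set of types with a given $\Delta$-type. This is a closed subspace of a countable product of discrete spaces, so it is completely metrizable.

Let $\psi(\xi,\xi',\zeta)$ be a formula, and let $q(\xi),r(\xi')$ be based on an algebraically closed set $A$. Call $q,r$ *$\psi$-dependent* if there are $c$ and realizations $a,a'$ of the restrictions of $q,r$ to $Ac$ such that $\psi(a,a',c)$ holds but $\psi(a,\xi',c)\notin r$. This does not depend on $A$. Two types are non-orthogonal iff they are $\psi$-dependent for some $\psi$.

$\circledast_2$ The $\psi$-dependent pairs form a closed set.

[Why? Let $\psi$-dependent pairs $(q_n,r_n)$ converge to $(q,r)$, with all these types based on $A$. The conditions on $c,a,a'$ for $(q,r)$ form a partial type, written with the defining formulas of $q$ and $r$. A finite part of it involves only finitely many definitions. So it is satisfied by the witnesses for $(q_n,r_n)$ when $n$ is large.]

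Fix a finite tuple of variables for which the set $\mathcal X$ of non-algebraic types below $y_1$ is non-empty. All our sets $\Delta$ contain equality, so a type with the $\Delta$-type of a member of $\mathcal X$ is non-algebraic.

*Stage C: removing part of a support.*

$\circledast_3$ For every finite $\Delta$ there is $k<\omega$ with the following property. If $q\in\mathcal X$ and $s_0,\dots,s_k\in\mathbb B$ are pairwise disjoint, then some $q'\in\mathcal X$ has the same $\Delta$-type as $q$ and lies below $[q]\setminus s_j$ for some $j$.

[Why? We may assume that $s_j\le[q]$. Let $q$ be based on a model $M'$ over which all the $s_j$ are invariant, and let $d$ realize $q|M'$. By 1.5 there are tuples $m_j$ with
$$[m_j/M']\le s_j\vee(1\setminus[q]),\qquad [d/M'm_j]\le[q]\setminus s_j.$$
By 1.3(3) and 1.4, $m_j$ is dominated over $M'$ by an independent pair $a_j,b_j$ with $[a_j/M']\le s_j$ and $[b_j/M']\wedge[q]=0$. Choose the triples $m_ja_jb_j$ independent over $M'd$.

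Since $b_j\downarrow_{M'}d$, the tuple $b_j$ is independent over $M'$ from the other triples. The type of $a_j$ is orthogonal to those of all the $b_i$ and of the other $a_i$. So all the $a_j,b_j$ are independent over $M'$. By domination, so are the $m_j$.

Let $q_j$ be the non-forking extension of ${\rm stp}(d/M'm_j)$, and suppose that no $q_j$ has the $\Delta$-type of $q$. Choose $\varphi_j\in\Delta$ and $c_j$ such that $q_j$ and $q$ disagree on $\varphi_j(\xi,c_j)$. We may take $c_j$ independent over $M'm_j$ from everything else chosen. Then the $c_j$ are independent over $M'$, and $d$ disagrees with $q$ on each $\varphi_j(\xi,c_j)$.

For $n\le k$, let $d_n$ realize the non-forking extension of ${\rm tp}(d/M'c_{<n})$ to $M'c_{\le k}$. It realizes $q|M'c_{\ge n}$. So it disagrees with $q$ on $\varphi_j(\xi,c_j)$ exactly when $j<n$. For $k$ large in terms of $\Delta$, this contradicts stability.]

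$\circledast_4$ Given $q\in\mathcal X$, a finite $\Delta$ and $\psi$, some $q'\in\mathcal X$ has the same $\Delta$-type as $q$ and is not $\psi$-dependent with $v$.

[Why? Take $k$ from $\circledast_3$, and take independent conjugates $(y^n_0,\dots,y^n_k)$ of $(y_0,\dots,y_k)$ over $M_1$, for $n<\omega$. Applying $\circledast_3$ repeatedly gives $q=q_0,q_1,\ldots$ in $\mathcal X$, all with the same $\Delta$-type, such that $[q_{n+1}]\le[q_n]\setminus y^n_{j(n)}$ for some $j(n)\le k$. Some value of $j(n)$ occurs infinitely often. So $\bigvee_n y^n_{j(n)}=E$, by $\circledast_1$ and 1.3(5).

Choose $r_n$ with support $y^n_{j(n)}$, and a model $M'$ on which $v$ and all $q_n,r_n$ are based. Let $d$ realize $v|M'$. By 1.4, it is dominated over $M'$ by a countable independent family $\bar f$ of realizations of the $r_n$.

Suppose every $q_n$ is $\psi$-dependent with $v$. By saturation there are $c_n\in M'$ and $a_n$ realizing $q_n|M'$ such that $\psi(a_n,d,c_n)$ holds but $\psi(a_n,\xi',c_n)\notin v$. By orthogonality, each finite part of $\bar f$ is independent from $a_nc_n$ over $M'$ for all large $n$. Let $ac$ realize an accumulation point of the types ${\rm tp}(a_nc_n/M'd\bar f)$ in the Stone space. By definability of types, $ac\downarrow_{M'}\bar f$ and $ac\not\downarrow_{M'}d$. This contradicts domination.]

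*Stage D: limit types.* Choose a countable non-empty $\mathcal X_0\subseteq\mathcal X$ closed under witnesses for $\circledast_4$. Its closure $P$ is a Polish space of non-algebraic types. They are all definable over a single countable algebraically closed set $W$. By $\circledast_2$ and $\circledast_4$, the types orthogonal to $v$ form a comeagre subset of $P$.

Apply 1.5 over $M_1$ to $W$ and $1\setminus[M]$. This gives a model $M_*\supseteq M_1$ with
$$[M_*/M_1]\wedge[M]=0,\qquad [W/M_*]\le[M].$$
Since $[g_0g_1/M_1]\le[M]$, we have $g_0g_1\downarrow_{M_1}M_*$. So some automorphism $\sigma$ over $M_*$ interchanges $g_0$ and $g_1$. It maps $y_1=x_1\setminus x_0$ to $x_0\setminus x_1$. Hence $q\perp\sigma q$ for every $q\in\mathcal X_0$.

By 1.4 there is $h$ satisfying (a). Then $W$ is isolated over $M_*h$. So we can choose $M'=M[h]$ such that $W$ lies in a prime model over $M_*\cup M'$. By NDOP, every $u\in P$ is below $[M_*]\vee[M']$.

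Let $\tau$ be an automorphism over $M'$ with $\tau W\downarrow_{M'}W$. By 1.3(4), every $q\in\mathcal X_0$ is orthogonal to $M'$, and so to $\tau q$. Conversely, if $u\in P$ and $u\perp\tau u$, then $[u]\wedge[M']=0$ by 1.3(5). In that case $[u]\le[M_*]\setminus[M]$.

By $\circledast_2$, each of the following conditions defines a $G_\delta$ subset of $P$:
$$u\perp\sigma u,\qquad u\perp\tau u,\qquad u\perp r\quad(\text{for a fixed } r\perp v).$$
Each of these sets contains $\mathcal X_0$, so each is comeagre.

By the Baire category theorem, we can choose $u_\alpha\in P$ by induction on $\alpha<\omega_1$ so that $u_\alpha$ is orthogonal to $v$, $\sigma u_\alpha$ and $\tau u_\alpha$, and so that $[u_\alpha]$ is disjoint from $e_\beta$ for all $\beta<\alpha$. Here $e_\beta$ is the hull of $[u_\beta]$ over $M_*$. The induction continues because $e_\beta$ is a support, and it is disjoint from the $M_*$-invariant element $E$. Being $M_*$-invariant, the $e_\alpha$ are pairwise disjoint.

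*Stage E: checking (b) and (c).* Choose a tuple $w$ from $M_*$ with $hW\downarrow_w M_*$. By 1.3(4), $[u_\alpha]\le[Mw]\setminus[M]$, and so the same holds for $e_\alpha$. By 1.3(5), $e_\alpha$ is invariant over a Morley sequence of ${\rm tp}(W/M_*)$, which is independent from $M_*$ over $Mw$. So $e_\alpha$ is $Mw$-invariant by 1.3(2). This gives (b).

For (c), move $M_*$ over ${\rm acl}(MwhW)$, conjugating $\sigma$ accordingly, so that $M_*\downarrow_{MwhW}Y$. Then $M_*\downarrow_{Mw}hY$, and so $h\downarrow_{M_*}Y$. By (a), $W\downarrow_{M_*}Y$. Choose $W'$ with the type of $\sigma W$ over $M_*W$ and with $W'\downarrow_{M_*W}Y$. Some automorphism $\rho$ over ${\rm acl}(M_*Y)$ takes $W$ to $W'$, and $\rho u_\alpha\perp u_\alpha$. So a $Y$-invariant $x\le[u_\alpha]$ lies below $[u_\alpha]\wedge[\rho u_\alpha]=0$. $\square_{5.1}$

**5.2 Theorem.** *If $T$ has NDOP and is not rigid, then $I(\lambda)=2^\lambda$ for every large enough $\lambda=\lambda^{\aleph_0}$.*

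*Proof. Stage A: the models.* Take the objects of 5.1. Put $\theta=|M_*|^{\aleph_0}$ and assume $\lambda>\theta$. For each regular $\nu$ with $\theta<\nu\le\lambda$, let $S_\nu\subseteq\{\delta<\nu:{\rm cf}(\delta)=\omega_1\}$. For each $\delta$ of cofinality $\omega_1$ fix an increasing cofinal sequence $\langle\delta_\alpha:\alpha<\omega_1\rangle$.

Choose copies $M_{\nu,\delta}$ of $M_*$ for $\delta\in S_\nu$, and copies $h_{\nu,i}$ of $h$ for $i<\nu$, all independent over $M$. Call these the *generators*, and let $N^0$ be prime over them.

Since $W$ is isolated over $M_*h$, the map over $M$ taking $(M_*,h)$ to $(M_{\nu,\delta},h_{\nu,\delta_\alpha})$ extends so as to take $W$ to a tuple $W_{\nu,\delta,\alpha}$ from $N^0$. Write $w_{\nu,\delta}$, $u_{\nu,\delta,\alpha}$ and $e_{\nu,\delta,\alpha}$ for the images of $w$, $u_\alpha$ and $e_\alpha$. By (b) and 1.3(4), the $e_{\nu,\delta,\alpha}$ are pairwise disjoint.

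Let $J$ be the union of Morley sets of the $u_{\nu,\delta,\alpha}$ over $N^0$, each of the corresponding size $\nu$. It is independent over $N^0$. Let $N$ be prime over $N^0J$. Then $|N|=\lambda$.

*Stage B: dimensions.* For any regular $\nu>\theta$, let $E_\nu(N)$ be the join of the supports of the types which have, in $N$, a countable base and a Morley set of size $\nu$.

$\circledast_1$ $E_\nu(N)\setminus[M]=\bigvee\{[u_{\nu',\delta,\alpha}]:\nu'\ge\nu\}$.

[Why? The inequality $\ge$ is clear. If equality fails, then by 1.3(3) and 1.4 some non-algebraic $r$ has a Morley set $K\subseteq N$ of size $\nu$ and is orthogonal to $M$ and to all these types. By 1.3(1), the set $J_0$ of members of $J$ whose types are non-orthogonal to $r$ has size $<\nu$.

Take a closed $\mathfrak B\supseteq\theta$ of size $\theta$, and put $M'=N\cap\mathfrak B$. The types of the members of $J_0$ are based on $M'$, and $J_0\downarrow_{M'}N^0$ by 0.3(5). Let $G$ be the union of the generators with index outside $\mathfrak B$. By 0.3(1), (2) and (5), $G\downarrow_M M'$ and $G$ dominates $N^0$ over $M'$.

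Discard fewer than $\nu$ members of $K$ so that it is a Morley set over $M'J_0$. As $r$ is orthogonal to $M$, we get $KJ_0\downarrow_{M'}G$, and hence $KJ_0\downarrow_{M'}N^0$. By orthogonality to the remaining members of $J$, the set $K$ is a Morley set over $M'N^0J$. But $N$ is prime over this set and $\nu>\aleph_1$, contradicting 0.3(1).]

Put $F_\nu(N)=E_\nu(N)\setminus E_{\nu^+}(N)$. Isomorphisms preserve this element. By $\circledast_1$,
$$F_\nu(N)\setminus[M]=\bigvee_{\delta,\alpha}[u_{\nu,\delta,\alpha}],\qquad F_\nu(N)\wedge e_{\nu,\delta,\alpha}=[u_{\nu,\delta,\alpha}]. \tag{$*$}$$

*Stage C: recovering the sets.* Let $N'$ be built in the same way from sets $S'_\nu$, with all its data marked by primes.

$\circledast_2$ If $S_\nu\setminus S'_\nu$ is stationary for some $\nu$, then $N\not\cong N'$.

Suppose that $f:N\to N'$ is an isomorphism, and extend it to an automorphism of $\mathfrak C$. We drop the index $\nu$ from the data. Choose an increasing continuous chain $\langle\mathfrak B_i:i<\nu\rangle$ of elementary submodels of size $<\nu$, with $\theta\subseteq\mathfrak B_0$ and $\mathfrak B_i\in\mathfrak B_{i+1}$. Put $A_i=N\cap\mathfrak B_i$ and $A'_i=N'\cap\mathfrak B_i=f(A_i)$. Choose $\delta\in S\setminus S'$ with $\mathfrak B_\delta\cap\nu=\delta$.

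By 0.3(5), $M_\delta\downarrow_M A_\delta$. So each $f(e_{\delta,\alpha})$ is disjoint from $[A'_\delta]$. In particular it is disjoint from $[M]$, and from $[u'_{\varepsilon,\alpha'}]$ whenever $\varepsilon<\delta$.

Put $b=f(w_\delta)$, so that $f(e_{\delta,\alpha})\le[A'_\delta b]$. There is a countable set $\Gamma\subseteq S'\setminus\delta$ such that $M'_\varepsilon\downarrow_M A'_\delta b$ for every other $\varepsilon\in S'\setminus\delta$. By $(*)$ and 1.3(4), we obtain:

$(**)$ For every $\alpha$, the element $f([u_{\delta,\alpha}])$ meets $[u'_{\varepsilon,\alpha'}]$ for some $\varepsilon\in\Gamma$ and $\alpha'<\omega_1$.

Let $\varepsilon\in\Gamma$. Since $\delta\notin S'$, we have $\varepsilon>\delta$. So only countably many $\alpha'$ satisfy $\varepsilon_{\alpha'}<\delta$. Let $b_\varepsilon$ be the tuple consisting of $b$ and the $W'_{\varepsilon,\alpha'}$ for these $\alpha'$. Let $Y_\varepsilon$ consist of $M'_\varepsilon$ and the remaining $W'_{\varepsilon,\alpha'}$.

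By (a), $Y_\varepsilon$ is dominated over $M'_\varepsilon$ by generators with index outside $\mathfrak B_\delta$. Hence $Y_\varepsilon\downarrow_M A'_\delta$. Since $\Gamma$ and the $b_\varepsilon$ are countable and ${\rm cf}(\delta)=\omega_1$, there is a single $\beta<\delta$ with
$$b_\varepsilon Y_\varepsilon\downarrow_{A'_\beta}A'_\delta\qquad\text{for all }\varepsilon\in\Gamma.$$
Choose $\alpha$ with $\delta_\alpha\notin\mathfrak B_\beta$. Then $h_{\delta_\alpha}$ lies in $A_\delta$ and is independent from $A_\beta$ over $M$.

Take $\varepsilon,\alpha'$ from $(**)$ for this $\alpha$, and put $Y=M\cup f^{-1}(b_\varepsilon Y_\varepsilon)$. Then $w_\delta\subseteq Y$ and $h_{\delta_\alpha}\downarrow_M Y$. The element
$$x=e_{\delta,\alpha}\wedge f^{-1}\big([u'_{\varepsilon,\alpha'}]\big)$$
is non-zero and $Y$-invariant. By $(*)$ it lies below $[u_{\delta,\alpha}]$. This contradicts (c), and proves $\circledast_2$.

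Finally, for each $\nu$ split the ordinals of cofinality $\omega_1$ below $\nu$ into $\nu$ stationary sets, and let $S_\nu$ range over their unions. By $\circledast_2$, this gives $\prod_\nu2^\nu=2^\lambda$ pairwise non-isomorphic models. $\square_{5.2}$

*Proof of Theorem 0.1.* Part (1) is 3.4. Part (2) follows from 0.4(1), 4.1 and 5.2. $\square_{0.1}$

## §6 Concluding remarks

**(A) Strongly stable theories.** These theories are rigid. Indeed, in Stage A of 5.1, take a non-algebraic restriction of $v$ to finitely many variables. Its support is $M_1$-invariant, so by $\circledast_1$ it meets each of the disjoint elements $y_j$. It therefore has infinite weight, which strong stability excludes (see [KP11]). So for strongly stable $T$ the dividing line is just NDOP together with shallowness.

**(B) Is rigidity automatic?** We do not know whether a countable stable theory with NDOP can fail to be rigid. Theorem 0.1 covers both possibilities.

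**(C) Uncountable languages.** Countability is used in an essential way in 0.4(2) and in the Baire category argument of 5.1. The corresponding problem for $|T|^+$-saturated models of uncountable theories is not addressed here.
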